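\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Trim}{\operatorname{Trim}}
\newcommand{\NL}{\mathsf{NL}}

\title{Approximate Shortest Paths in Nearly Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a $(1+\epsilon)$-approximate shortest path in a weighted undirected $n$-vertex graph using $O(\log n\cdot(\log\log n+\log(1/\epsilon)))$ bits of work space. For constant $\epsilon$, this is $O(\log n\log\log n)$.

The exact problem is $\NL$-complete. To our knowledge, the $O(\log^2 n)$ bound that follows from Savitch's theorem was the best known for every constant approximation factor. For $\epsilon\le 1/\log n$, an asymptotic improvement of our bound would improve Savitch's theorem itself.

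Our approach adapts the combination of limited-scale hopsets and emulators that Dory and Matar developed for massively parallel computation. We never store these structures. Instead, we keep their degrees small at both ends of every edge, so that a single vertex register can move along their edges and back.
\end{abstract}

\tableofcontents

\section{Introduction}

How much memory is needed to find one's way in a graph? In the space-bounded model, the graph is written on a read-only tape, the answer goes to a write-only tape, and only the bits on the work tape are counted. One vertex name takes $\log n$ bits. In 1970, Savitch \cite{Sav70} showed that $O(\log^2 n)$ bits suffice for reachability. His algorithm tries every midpoint of the path and recurses on both halves, keeping one name at each of $\log n$ levels. The same method computes distances.

\paragraph{Algorithms for Undirected Graphs.}
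Much better bounds are known for undirected connectivity. Random walks solve it in randomized logarithmic space \cite{AKL79}. The deterministic bound was reduced to $O(\log^{3/2}n)$ \cite{NSW92} and $O(\log^{4/3}n)$ \cite{ATWZ00}. Trifonov \cite{Tri08} then obtained $O(\log n\log\log n)$, and independently Reingold \cite{Rei08} obtained $O(\log n)$. Undirected Laplacian systems, and hence hitting times, can be approximated in space $O(\log n\log\log n)$ \cite{MRSV17}.

\paragraph{Distance Computation in Small Space.}
These results do not extend to distances. The path found by a connectivity algorithm can be polynomially longer than a shortest path. Moreover, computing exact distances is $\NL$-complete even in unweighted undirected graphs (see \cite{Tan07}), so it is as hard as directed reachability.

This makes approximation the natural goal. Tantau \cite{Tan07} developed a theory of logarithmic-space approximation, with shortest paths among its main examples. Logarithmic space suffices for special classes: there is an approximation scheme for graphs of bounded independence number \cite{NT05}, and an exact algorithm for bounded treewidth \cite{EJT10}. For general undirected graphs there are efficient parallel approximations \cite{Coh00,ASZ20,Li20}, but simulating them does not beat Savitch's bound. We are not aware of an $o(\log^2 n)$-space algorithm for any constant factor, even a randomized one for unweighted graphs.

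\begin{question}\label{q:main}
Can distances in undirected graphs be approximated within a constant factor in $o(\log^2 n)$ space?
\end{question}

\subsection{Our Contribution}

We give a positive answer to Question \ref{q:main}. The factor is $1+\epsilon$, the space is nearly logarithmic, and the algorithm is deterministic.

\paragraph{Approximate Shortest Paths.}
Throughout, edge weights are positive integers with $\mathrm{poly}(n)$ bits.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that receives a weighted undirected graph on $n$ vertices, two vertices $s,t$, and a parameter $\epsilon\in[1/n,1]$, and outputs an $s$--$t$ path of weight at most $(1+\epsilon)d(s,t)$, or reports that no $s$--$t$ path exists. Its work space is
\[
O\bigl(\log n\cdot(\log\log n+\log(1/\epsilon))\bigr).
\]
\end{theorem}

The space is $o(\log^2 n)$ whenever $\epsilon=n^{-o(1)}$. By going over all pairs, one also approximates the diameter, the radius and all eccentricities within the same bound.

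\paragraph{Dependence on the Accuracy.}
For $\epsilon\le1/\log n$, our bound is $O(\log n\log(1/\epsilon))$. A standard layering argument shows that improving it would improve Savitch's theorem.

\begin{theorem}\label{thm:barrier}
Let $k=k(n)\in[2,n]$ be an integer computable in logarithmic space. Suppose that $(1+1/k)$-approximate distances in unweighted undirected graphs on $(k+1)n$ vertices can be computed in space $S(n)\ge\log n$. Then directed reachability on $n$ vertices can be decided in space $O(S(n)\log n/\log k)$.
\end{theorem}

For constant $\epsilon$, we do not reach $O(\log n)$ space, and our time bound is $n^{O(\log\log n)}$. Removing the last $\log\log n$ factor remains open.

\section{Technical Overview}

Our starting point is the work of Dory and Matar \cite{DM24} on massively parallel computation. They handle close pairs with a limited-scale hopset, and use this hopset to build an emulator for distant pairs. Both structures come from one edge selection procedure over a sampled hierarchy $V=A_0\supseteq A_1\supseteq\cdots$. To save memory, a vertex of $A_i$ collects its neighborhood only if no vertex of $A_{i+1}$ is nearby, and only to half of the radius that was checked. As a result, few explorations pass through any vertex. We use this last property to make explorations reversible.

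\paragraph{Dealing with Close Pairs via Hopsets.}
Fix a constant $\epsilon$. In our hierarchy, a ball that misses $A_b$ contains at most $D^{b-a}$ vertices of $A_a$, where $D$ is polylogarithmic. Suppose that we join two vertices of $A_a$ only when they are much closer to each other than to $A_b$. Then \emph{both} ends of the new edge have degree at most $D^{b-a}$. The edge can be named from either end with $(b-a)\log D$ bits. We can therefore overwrite the current vertex with its neighbor, and remember only the short name of the way back. In Savitch's recursion, this short name takes the place of a full vertex name.

\paragraph{Dealing with Distant Pairs via Emulators.}
A hopset edge of this kind advances by a constant fraction of the distance to $A_b$. If a path needs many such edges, then it passes close to $A_b$, relative to its length. A cheap detour makes it visit $A_b$. Hence, paths with few hopset edges form an emulator on $A_b$. We build the next hopset on this emulator, where names are short again.

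\paragraph{Choosing the Levels.}
The difficulty is that a path may alternate between dense and sparse regions. We must avoid holding a long name from a sparse region while recursing into a dense one, as this could be repeated at every scale. We therefore adapt the gap $b-a$ to the path. We halve it on parts that can be routed through higher levels, and double it on parts that cannot. A linear potential shows that the gaps along any branch of the recursion sum to $O(\log n/\log D)$. Each step combines at most $D$ pieces, using $\log D$ levels of binary recursion. The stack thus has
\[
O(\log n/\log D)\cdot\log D\cdot\log D=O(\log n\log\log n)
\]
bits. The algorithm does not know the right levels. It tries all choices that fit within this budget.

\paragraph{Comparison to Previous Approaches.}
The algorithm of \cite{DM24}, and the later deterministic \cite{CDMV26} and weighted \cite{CQ26} algorithms, collect a sparse graph on one machine with near-linear memory. They do not give small-space algorithms. Sampled hierarchies and occasional detours go back to the constructions of \cite{Coh00,EP04,TZ06}. Related detour arguments appear in \cite{AG13}, and repeated reduction to a sampled vertex set appears in \cite{ASZ20}.

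Our reversible moves are the rotation maps of \cite{RVW02,Rei08}. Describing vertices by short routes and comparing them bit by bit follows Trifonov \cite{Tri08}, whose algorithm also varies its degree thresholds, following \cite{CL95}. Our sampler uses the gradually increasing independence of \cite{CRSW13}. The new ingredients are the edge selection rule with a budget, and the proof that every shortest path has an approximation that fits within the budget.

\subsection{Outline}
Section \ref{sec:prel} fixes notation. Section \ref{sec:frame} presents the framework, which estimates distances in unweighted graphs. Section \ref{sec:app} adds path reporting and weights, and proves Theorem \ref{thm:barrier}.

\subsection{Preliminaries}\label{sec:prel}

Logarithms are to base $2$, and $n$ is larger than a suitable constant. We may assume that $1/\epsilon$ is an integer. Adding isolated vertices turns any $\epsilon\ge n^{-O(1)}$ into $\epsilon\ge1/n$, and changes our bounds only by a constant factor. We use the standard fact that the space bounds of composed algorithms add up, since intermediate outputs can be recomputed on demand.

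We write $B(u,r)=\{v:d(u,v)\le r\}$ for a ball, and $|W|$ for the number of edges of a walk $W$. An auxiliary \emph{graph} is a symmetric relation on $V=\{1,\dots,n\}$, possibly with loops. The composition $Y\circ Y'$ consists of the pairs $(u,v)$ such that $(u,x)\in Y$ and $(x,v)\in Y'$ for some $x$.

A random bit string is \emph{$\delta$-biased} if the parity $\chi$ of every nonempty set of positions satisfies $|\mathbb{E}(-1)^\chi|\le\delta$. We need one external result.

\begin{lemma}[\cite{AGHP92}]\label{lem:bias}
Let $x,y$ be independent uniform elements of $\mathrm{GF}(2^f)$. The $M$ bits $\langle x^j,y\rangle$, $0\le j<M$, form an $(M/2^f)$-biased string. Here $\langle\cdot,\cdot\rangle$ is the inner product modulo $2$ of the binary representations.
\end{lemma}

Each bit can be computed from $x,y$ in space $O(f+\log M)$. This includes finding an irreducible polynomial by exhaustive search.

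\section{The General Framework}\label{sec:frame}

In this section, $G=(V,E)$ is unweighted and $\epsilon\in[1/n,1]$. Set
\[
\ell=1000\left\lceil\log\frac{\log n}{\epsilon}\right\rceil,\qquad L=2^\ell,\qquad D=L^4 .
\]
Let $\lambda$ be the smallest positive integer with $L^{\lambda+1}>n$. Either $\lambda=1$ or $L^\lambda\le n$. Hence $\lambda\le\log n$ and $\lambda\ell=O(\log n)$. Our total \emph{budget} is
\[
T=10\lambda\log D=O(\log n).
\]

\subsection{Sampling}

A \emph{hierarchy} is a sequence $V=A_0\supseteq A_1\supseteq\dots\supseteq A_\lambda=\emptyset$. It is \emph{good} if, for all $0\le a<b\le\lambda$, every ball that is disjoint from $A_b$ contains at most $D^{b-a}$ vertices of $A_a$.

\begin{lemma}\label{lem:sample}
One can assign a hierarchy to every seed of $O(\log n\log\log n)$ bits, so that at least one seed gives a good hierarchy. Given the seed, membership in $A_a$ can be decided in $O(\log n)$ additional space.
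\end{lemma}

\begin{proof}
The seed describes $\lceil4\log\log n\rceil$ independent strings from Lemma \ref{lem:bias}. Each has bias $\delta=n^{-104}$ and assigns $\lceil\log n\rceil$ bits to every vertex.

For $1\le a<\lambda$, we define a set $Z_a$ in stages. Let $k_0=(a+1)\ell\le\log n$. As long as $k_i>\ell$, stage $i$ keeps the vertices whose first $\lfloor k_i/4\rfloor$ bits in string $i$ are zero, and sets $k_{i+1}=k_i-\lfloor k_i/4\rfloor$. Since $k_{i+1}\le0.8k_i$, there are $r\le4\log\log n\le\ell/100$ stages, and $3\ell/4\le k_r\le\ell$. Let $Z_a$ consist of the vertices kept by all stages, and let $A_a=\bigcup_{c=a}^{\lambda-1}Z_c$. The space bound is immediate.

Fix a set $S$ of size $L^{a+1}=2^{k_0}$, and choose the seed at random. We claim that
\begin{equation}\label{eq:sample}
1\le|S\cap Z_a|\le L^2
\end{equation}
with probability at least $1-2rn^{-10}$. Let $S_i$ be the part of $S$ that reaches stage $i$. It suffices to maintain $2^{k_i-i}\le|S_i|\le2^{k_i+i}$ for all $i\le r$.

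Condition on the earlier strings, and assume this bound for some $i<r$. Write $k=k_i$, $N=|S_i|$ and $p=2^{-\lfloor k/4\rfloor}$, so that $2^{0.99k}\le N\le2^{1.01k}$. Let $q$ be the smallest even integer that is at least $50\log n/k$. Then $qk\le52\log n$. Let $I_x$ indicate that stage $i$ keeps $x$, and consider
\[
\mathbb{E}\Bigl[\Bigl(\sum_{x\in S_i}(I_x-p)\Bigr)^q\Bigr].
\]
For uniform bits, only the $q$-tuples in which no vertex appears exactly once contribute. There are at most $(q\sqrt N)^q$ of them, and each contributes at most $1$. A product of indicators $I_x$ is an average of signed parities, so the bias changes its expectation by at most $\delta$. The whole moment therefore changes by at most $(2N)^q\delta\le2^{2kq}\delta\le1$. By Markov's inequality,
\[
\Pr\Bigl[\bigl||S_{i+1}|-pN\bigr|>\frac{pN}{2}\Bigr]
\le2\Bigl(\frac{2q}{p\sqrt N}\Bigr)^q\le2\cdot2^{-kq/5}\le2n^{-10}.
\]
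Here we used $p\sqrt N\ge2^{0.245k}$ and $2q\le104\log n\le2^{0.045k}$. Outside this event, the bound holds for $i+1$. This proves the claim.

For each vertex $u$, order $V$ by distance from $u$, breaking ties by name. An \emph{$a$-window} is a set of $L^{a+1}$ consecutive vertices in one of these orders. There are at most $\lambda n^2$ windows, so some seed satisfies \eqref{eq:sample} for all of them. Fix this seed.

Let $B$ be a ball disjoint from $A_b$. It is a prefix of one of the orders. We have $|B|<L^{b+1}$: for $b<\lambda$ the ball cannot contain a $b$-window, and for $b=\lambda$ we have $n<L^{\lambda+1}$. This settles the case $a=0$. For $1\le c<\lambda$, the ball is covered by $\max\{1,L^{b-c}\}$ many $c$-windows. Hence, for $1\le a<b$,
\[
|B\cap A_a|\le\lambda L^{b-a+2}\le L^{b-a+3}\le D^{b-a}. \qedhere
\]
\end{proof}

\subsection{Selecting Edges}

Fix a hierarchy, not necessarily a good one. For a graph $Y$, define $\Trim_{a,g}(Y)$ in two steps. First, restrict $Y$ to $A_a$. Then, delete every edge with an endpoint that has more than $D^g$ neighbors in this restriction. The result has maximum degree at most $D^g$.

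We store distance bounds in floating point. Let $K=\lceil4T/\epsilon\rceil$, and let $\Omega$ be the set of numbers $j2^e\le4n$ with integers $1\le j\le K$ and $e\ge0$. A member of $\Omega$ takes $O(\ell)$ bits. Rounding a positive integer up to the form $j2^e$ increases it by a factor of at most $1+2/K$.

For every budget $\tau\in[0,T]$ we define a family $\mathcal F_\tau$ of pairs $(Y,w)$, where $Y$ is a graph and $w\in\Omega$. The family consists of $(G,1)$ and of the pairs $(X_\tau^{a,g,w},w)$ for all $0\le a<\lambda$, $1\le g\le\tau$ and $w\in\Omega$, where
\begin{equation}\label{eq:select}
X_\tau^{a,g,w}=\Trim_{a,g}\Biggl(\ \bigcup_{\substack{(Y_1,w_1),(Y_2,w_2)\in\mathcal F_{\tau-g}\\ w_1+w_2\le w}}
\Trim_{a,g}(Y_1)\circ\Trim_{a,g}(Y_2)\Biggr).
\end{equation}
The union is symmetric, as both orders of $Y_1,Y_2$ occur. In words, an edge may be formed from two earlier edges, and allowing degree $D^g$ consumes $g$ units of budget.

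\begin{lemma}\label{lem:sound}
If $(Y,w)\in\mathcal F_\tau$ and $(u,v)\in Y$, then $d(u,v)\le w$.
\end{lemma}
\begin{proof}
This follows from \eqref{eq:select} and the triangle inequality, by induction on $\tau$.
\end{proof}

\paragraph{The Algorithm.}
Given $s\ne t$, go over all seeds of Lemma \ref{lem:sample} and all $(Y,w)\in\mathcal F_T$. Output the smallest $w$ for which $(s,t)\in Y$, or $\infty$ if there is none.

\subsection{Implementation and Space Complexity}

The work tape holds the seed, a \emph{register} with one vertex name, a scratch area of $O(\log n)$ bits, and a stack. All subroutines share the register and the scratch area. No subroutine expects the scratch area to survive a call.

A \emph{navigator} for a graph $Y$ is a subroutine with an integer argument $i$. Let $v$ be the vertex in the register. If $v$ has fewer than $i$ neighbors in $Y$, the navigator reports failure and ends with $v$ in the register. Otherwise, it ends with the $i$th smallest neighbor $v'$ of $v$ in the register, and returns the position of $v$ among the neighbors of $v'$. Calling it again with the returned value undoes the move.

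\begin{lemma}\label{lem:frame}
Let $Y_1,\dots,Y_M$ be graphs of maximum degree at most $\Delta$. Let $I\subseteq\{1,\dots,M\}^2$ be symmetric and decidable in the scratch area, and let $R=\bigcup_{(i,j)\in I}Y_i\circ Y_j$. Then $\Trim_{a,g}(R)$ has a navigator that calls the navigators of the $Y_i$ and, apart from its parameters and argument, keeps $O(\log(M\Delta)+\log\log n)$ bits on the stack.
\end{lemma}

\begin{proof}
A \emph{route} is a tuple $(i,p,j,q)$ with $(i,j)\in I$ and $1\le p,q\le\Delta$. To follow it, call the navigator of $Y_i$ with $p$, and then that of $Y_j$ with $q$. If a call fails, undo any move already made and declare the route invalid. Otherwise, the calls return $p',q'$, and the route $(j,q',i,p')$ leads back. The destinations of the valid routes are exactly the $R$-neighbors of the current vertex.

Each of the following operations restores the register when it ends.
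\begin{enumerate}
\item \emph{Compare the destinations of two valid routes.} For each bit position, starting from the most significant one, follow the first route, read that bit of the register, and go back. Do the same for the second route. The position takes $O(\log\log n)$ bits.
\item \emph{Test whether a route is canonical}, meaning that it is valid, its destination is in $A_a$, and no lexicographically earlier valid route has the same destination. Membership in $A_a$ is tested at the destination, in the scratch area. The last condition is tested with operation 1.
\item \emph{Test whether the current vertex survives}, meaning that it is in $A_a$ and has at most $D^g$ canonical routes. This takes a counter and operation 2.
\item \emph{Test whether a route is live}, meaning that it is canonical and both its ends survive. To test the destination, follow the route, apply operation 3, and go back.
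\item \emph{Compute the rank of a valid route}, defined as one plus the number of live routes with a smaller destination.
\end{enumerate}

The live routes correspond bijectively to the neighbors in $\Trim_{a,g}(R)$. The navigator looks for the live route whose rank equals its argument, and fails if there is none. It follows this route, computes the rank of the reverse route at the new vertex, and returns that rank.

The operations are nested to constant depth. Each stores a constant number of routes, bit positions, and counters bounded by $(M\Delta)^2+1$.
\end{proof}

\begin{lemma}\label{lem:space}
The algorithm runs in space $O(\ell\log n)$.
\end{lemma}

\begin{proof}
We show that, for an absolute constant $C$, the graph $X_\tau^{a,g,w}$ has a navigator whose entire stack takes at most $C(2\tau-g)\ell$ bits. The proof is by induction on $\tau$.

A member of $\mathcal F_{\tau-g}$ is specified by $O(\ell)$ bits. Apply Lemma \ref{lem:frame} to \eqref{eq:select}, with the graphs $\Trim_{a,g}(Y)$ as the $Y_i$. Here $M=2^{O(\ell)}$ and $\Delta=D^g$. This takes at most $Cg\ell$ bits, including the parameters and the arguments passed to the calls.

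It remains to navigate in $\Trim_{a,g}(Y)$. If $Y=G$, this is done directly in the scratch area. Otherwise $Y=X_{\tau-g}^{a',g',w'}$, which has maximum degree at most $D^{g'}$. Apply Lemma \ref{lem:frame} to $Y$ and the identity relation, with $I=\{(1,2),(2,1)\}$. This adds at most $Cg'\ell$ bits. By induction, the total is at most
\[
Cg\ell+Cg'\ell+C\bigl(2(\tau-g)-g'\bigr)\ell=C(2\tau-g)\ell .
\]

To test whether $(s,t)\in Y$, try each neighbor index with $s$ in the register, and compare the result with $t$. The stack takes $O(T\ell)=O(\ell\log n)$ bits, and the seed takes $O(\log n\log\log n)=O(\ell\log n)$ bits.
\end{proof}

\subsection{Analysis of the Stretch}

We first describe the walks that the algorithm detects. A \emph{decomposition} of a nonempty walk $W$ is a binary tree whose nodes are subwalks of $W$. The root is $W$, the leaves are single edges, and every internal node is the concatenation of its two children. An internal node $Q$, with first vertex $u$, carries a label $(a,g)$ with $0\le a<\lambda$ and $g\ge1$, such that:
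\begin{enumerate}
\item[(i)] both ends of $Q$, and the vertex at which it is split, belong to $A_a$;
\item[(ii)] $|B(u,4|Q|)\cap A_a|\le D^g$.
\end{enumerate}
The \emph{cost} of a decomposition is the largest sum of the values $g$ along a branch from the root to a leaf.

\begin{lemma}\label{lem:detect}
Let $W$ be an $s$--$t$ walk with $|W|\le2n$ that has a decomposition of cost at most $T$. Then $(s,t)\in Y$ for some $(Y,w)\in\mathcal F_T$ with $w\le(1+\epsilon)|W|$.
\end{lemma}

\begin{proof}
Set $w(Q)=1$ for a leaf. For an internal node, add the values of its children and round up to floating point. The tree has height at most $T$, so
\[
w(Q)\le(1+2/K)^T|Q|\le(1+\epsilon)|Q|\le2|Q| .
\]
In particular, $w(Q)\in\Omega$. We prove the following by induction: if the subtree of $Q$ has cost at most $\tau\le T$, then the ends of $Q$ are adjacent in some $Y$ with $(Y,w(Q))\in\mathcal F_\tau$.

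For a leaf, take $Y=G$. Otherwise, let $Q$ go from $u$ to $v$, be split at $x$, and have label $(a,g)$. By induction, $(u,x)\in Y_1$ and $(x,v)\in Y_2$ for members $(Y_1,w_1),(Y_2,w_2)$ of $\mathcal F_{\tau-g}$ with $w_1+w_2\le w(Q)$.

Consider \eqref{eq:select} with $w=w(Q)$. By Lemma \ref{lem:sound}, every graph that is trimmed there joins only vertices at distance at most $2|Q|$. Thus, all neighbors of $u,x,v$ in these graphs lie in $B(u,3|Q|)$. By (i) and (ii), none of these three vertices is excluded by a trimming. Hence $(u,v)\in X_\tau^{a,g,w(Q)}$.
\end{proof}

From now on, the hierarchy is good. We show that every shortest path has an approximation with a cheap decomposition. Set
\[
m=\lceil100\log n/\epsilon\rceil,\qquad h=5m,\qquad\sigma=(1+2/m)^2 .
\]
Then $141h\le D$ and $\sigma^{10\lambda}\le e^{0.4\epsilon}\le1+\epsilon\le2$.

Let $\rho_a(x)=d(x,A_a)$, which may be infinite. Note that $\rho_a(x)\le\rho_a(y)+d(x,y)$. For a walk $W=(x_0,\dots,x_r)$, define
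\[
\omega_a(W)=\sum_{i=0}^{r-1}\frac{1}{1+\rho_a(x_i)} .
\]
Roughly, this counts the hops needed to follow $W$ if a hop from $x$ may have length $1+\rho_a(x)$. It is additive under concatenation, and $\omega_0(W)=|W|$. We call $W$ \emph{$a$-short} if $\omega_a(W)\le h$. We call it \emph{$a$-sparse} if $\rho_a(x_0)>8|W|$.

The next lemma is the emulator step.

\begin{lemma}\label{lem:detour}
For every walk $W$ and level $a$, there is a walk $W'$ with the same ends and $|W'|\le(1+2/m)|W|$, which can be cut at vertices of $A_a$ into $a$-short segments.
\end{lemma}

\begin{proof}
An edge contributes at most $1$ to $\omega_a$. We can therefore divide $W$ into consecutive \emph{blocks} $Q$ with $m\le\omega_a(Q)<m+1$, followed by a remainder with $\omega_a<m$. By averaging, each block $Q$ has a vertex $x$ with $\rho_a(x)\le|Q|/m$. Call a nearest $A_a$-vertex to $x$ the \emph{pivot} of the block. Insert a detour from $x$ to the pivot and back, along a shortest path. This adds at most $2|Q|/m$ edges. Let $W'$ be the resulting walk, and cut it at the pivots.

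On a detour, the vertex at distance $j$ from the pivot has $\rho_a=j$. Each half of a detour thus has $\omega_a\le1+\ln n$. A segment consists of at most two such halves, and of parts of at most two blocks (counting the remainder as a block). Its value of $\omega_a$ is at most $2(1+\ln n)+2(m+1)\le h$.
\end{proof}

The number of segments may be large. The hopset step merges them into few pieces.

\begin{lemma}\label{lem:merge}
Let $a<\theta$, and let $W$ be $\theta$-short. Then the walk $W'$ of Lemma \ref{lem:detour} for level $a$ can be cut at vertices of $A_a$ into at most $70h$ pieces, each of which is $a$-short or $\theta$-sparse.
\end{lemma}

\begin{proof}
Divide $W$ into consecutive \emph{zones}, independently of its blocks. A zone that starts at $x$ takes the next $\lfloor\rho_\theta(x)/20\rfloor+1$ edges, or all remaining edges if there are fewer. Consider a zone of length $z$ other than the last one. We have $\rho_\theta(x)\le20z-1$, so each of its edges contributes at least $1/(21z)$ to $\omega_\theta(W)$. The zone contributes at least $1/21$. Hence there are at most $21h+1$ zones.

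For each zone, consider the blocks that it contains entirely, and keep the cuts at the pivots of the first and the last of them. Also keep the cut of every block that lies in no single zone. There is at most one such block per zone boundary. Drop all other cuts. At most $63h+2$ cuts remain, so there are at most $70h$ pieces.

A piece that consists of one segment is $a$-short. Any other piece $Q$ runs between the pivots of two blocks of the same zone. Let this zone start at $x$ and have length $z$. A block has at least $m$ edges, so $z\ge20$, and $\rho_\theta(x)\ge20(z-1)\ge19z$. The detours of the blocks in the zone have total length at most $2z/m\le z$. Thus $|Q|\le2z$, and the first vertex $u$ of $Q$ is within distance $2z$ of $x$. It follows that $\rho_\theta(u)\ge17z>8|Q|$.
\end{proof}

We now combine the two steps. A \emph{task} is a triple $(W,a,b)$, where $0\le a<b\le\lambda$ and $W$ is a walk with both ends in $A_a$. Each task is declared either \emph{general} or \emph{short}. In a short task, $W$ must be $a$-short. The \emph{potential} of a task is
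\[
\Psi=\begin{cases}
10b-3a&\text{for a general task,}\\
5b+2a&\text{for a short task with }a\ge1,\\
b&\text{for a short task with }a=0.
\end{cases}
\]
Always $1\le\Psi\le10\lambda$. The task is \emph{valid} if the first vertex $u$ of $W$ satisfies
\begin{equation}\label{eq:valid}
\rho_b(u)>4\sigma^\Psi|W| .
\end{equation}
Since $\sigma^\Psi\le2$, a task is valid whenever its walk is $b$-sparse.

\begin{lemma}\label{lem:step}
Let $(W,a,b)$ be a valid task with potential $\Psi$. There are a level $c\le a$ and a walk $W'$ with the same ends and $|W'|\le\sigma|W|$, which can be cut at vertices of $A_c$ into at most $D$ pieces. Each piece is a single edge, or the walk of a valid task with potential at most $\Psi-(b-c)$. Moreover, $b-c\le\Psi$.
\end{lemma}

\begin{proof}
Let $g=b-a$, and let $u$ be the first vertex of $W$. The last assertion holds because $\Psi\ge b$. We first construct the pieces, and then check validity.

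\textbf{Case 1:} the task is short and $a=0$. Then $|W|=\omega_0(W)\le h$. Take $c=0$ and cut $W$ into single edges.

\textbf{Case 2:} the task is short and $a\ge1$. Here $\Psi=7b-2g$. Take $c=\max\{0,a-g\}$, so that $c<a$ and $b-c\le2g$. Apply Lemma \ref{lem:merge} with the levels $c<a$.
\begin{itemize}
\item An $a$-sparse piece $Q$ becomes the general task $(Q,c,a)$. Its potential is $10a-3c\le7a+3g=\Psi-2g$.
\item Any other piece is $c$-short, and becomes the short task $(Q,c,b)$. If $c\ge1$, its potential is $5b+2(a-g)=\Psi-2g$. If $c=0$, its potential is $b\le\Psi-b$.
\end{itemize}

\textbf{Case 3:} the task is general and $g=1$. Take $c=a$ and apply Lemma \ref{lem:detour} at level $a$. As long as a vertex occurs twice in the list of ends and cut points, delete the segments between the two occurrences. The listed vertices are now distinct members of $A_a\cap B(u,\sigma|W|)$. By \eqref{eq:valid}, this ball misses $A_b$. The hierarchy is good, so at most $D$ segments remain. Each segment $Q$ becomes the short task $(Q,a,b)$, with potential at most $5b+2a=\Psi-5$.

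\textbf{Case 4:} the task is general and $g\ge2$. Take $c=a$ and $\theta=a+\lfloor g/2\rfloor$, so that $a<\theta<b$. Apply Lemma \ref{lem:detour} at level $\theta$. To the first and the last segment, or to the only segment, apply Lemma \ref{lem:merge} with the levels $a<\theta$. The segments between them, if any, form one middle piece. The length grows by a factor of at most $(1+2/m)^2=\sigma$, and there are at most $140h+1\le D$ pieces.
\begin{itemize}
\item The middle piece $Q$ becomes the general task $(Q,\theta,b)$. Its potential is $\Psi-3\lfloor g/2\rfloor\le\Psi-g$.
\item Among the other pieces, a $\theta$-sparse piece $Q$ becomes the general task $(Q,a,\theta)$. Its potential is $\Psi-10\lceil g/2\rceil\le\Psi-g$.
\item Each remaining piece $Q$ is $a$-short, and becomes the short task $(Q,a,b)$. Its potential is at most $5b+2a=\Psi-5g$.
\end{itemize}

\textbf{Validity.} A new task whose third entry is smaller than $b$ has a walk that is sparse at that level, so it is valid. Consider a new task whose third entry is $b$. Let its walk $Q$ start at $u'$. Then $d(u,u')\le|W'|-|Q|$, and \eqref{eq:valid} gives
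\[
\rho_b(u')>4\sigma^{\Psi-1}|W'|-(|W'|-|Q|)\ge4\sigma^{\Psi-1}|Q| .
\]
The potential of the new task is at most $\Psi-1$, so it is valid as well.
\end{proof}

\begin{lemma}\label{lem:decomp}
For every valid task $(W,a,b)$ with potential $\Psi$, there is a walk $W^*$ with the same ends and $|W^*|\le\sigma^\Psi|W|$, which is empty or has a decomposition of cost at most $\Psi\log D$.
\end{lemma}

\begin{proof}
We use induction on $\Psi$. Apply Lemma \ref{lem:step}, and replace the walk of each new task by the walk that the induction hypothesis provides. Let $W^*$ be the concatenation of the resulting pieces. Then $|W^*|\le\sigma^{\Psi-1}|W'|\le\sigma^\Psi|W|$.

Discard the empty pieces. Each of the others has a decomposition of cost at most $(\Psi-(b-c))\log D$, where a single edge has cost $0$. Join them by a balanced binary tree of height at most $\log D$, and label every new node by $(c,b-c)$. The total cost is at most $\Psi\log D$.

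Condition (i) holds for the new nodes, since all pieces have their ends in $A_c$. For (ii), let $u$ be the first vertex of $W$, and let a new node $Q$ start at $u'$. As $d(u,u')\le|W^*|-|Q|$, we have $B(u',4|Q|)\subseteq B(u,4|W^*|)$. By \eqref{eq:valid}, this ball misses $A_b$. It therefore contains at most $D^{b-c}$ vertices of $A_c$.
\end{proof}

\paragraph{Summary.}

\begin{corollary}\label{cor:dist}
Given an unweighted undirected graph, vertices $s,t$ and $\epsilon\in[1/n,1]$, one can deterministically compute a value $\hat d(s,t)$ with $d(s,t)\le\hat d(s,t)\le(1+\epsilon)d(s,t)$ in space $O(\log n\cdot(\log\log n+\log(1/\epsilon)))$.
\end{corollary}

\begin{proof}
Assume $s\ne t$. The space bound is Lemma \ref{lem:space}. By Lemma \ref{lem:sound}, no seed gives a value below $d(s,t)$. In particular, the output is $\infty$ if $s$ and $t$ are disconnected.

Otherwise, fix a seed with a good hierarchy and a shortest $s$--$t$ path $P$. The general task $(P,0,\lambda)$ has potential $10\lambda$, and it is valid because $A_\lambda=\emptyset$. Lemma \ref{lem:decomp} gives an $s$--$t$ walk of length at most $(1+\epsilon)d(s,t)\le2n$ with a decomposition of cost at most $T$. By Lemma \ref{lem:detect}, the output is at most $(1+\epsilon)^2d(s,t)$. Running the algorithm with $\epsilon/3$ completes the proof.
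\end{proof}

\section{Applications}\label{sec:app}

\subsection{Reporting a Path}

\begin{lemma}\label{lem:path}
Within the space bound of Corollary \ref{cor:dist}, one can output a simple $s$--$t$ path of length at most $(1+\epsilon)d(s,t)$ in an unweighted undirected graph, whenever $s$ and $t$ are connected.
\end{lemma}

\begin{proof}
Use the estimates $\hat d$ with accuracy $\epsilon'=\epsilon/\lceil15\log n\rceil$. We split a pair $(u,v)$ at distance $d\ge2$ as follows. Among the vertices $x$ with
\[
\max\{\hat d(u,x),\hat d(x,v)\}\le\tfrac34\hat d(u,v),
\]
choose the first one that minimizes $\hat d(u,x)+\hat d(x,v)$. A middle vertex of a shortest path qualifies, because $(1+\epsilon')\lceil d/2\rceil\le\frac34d$. The chosen vertex therefore satisfies
\[
d(u,x)+d(x,v)\le(1+\epsilon')d
\qquad\text{and}\qquad
\max\{d(u,x),d(x,v)\}\le\tfrac45d .
\]
Starting from $(s,t)$, split until all pairs are edges. The resulting tree has depth at most $4\log n$. Its leaves form a walk of length at most $(1+\epsilon')^{4\log n}d(s,t)\le(1+\epsilon)d(s,t)$.

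A node of this tree is specified by $O(\log n)$ left or right choices. Its pair is found by descending from the root and keeping only the current pair. The walk can thus be listed with $O(\log n)$ bits beyond the space for $\hat d$. Another $O(\log n)$ bits make it simple: on reaching a vertex, continue from its last occurrence in the walk.
\end{proof}

\subsection{Weighted Graphs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $s\ne t$. Let $\mu=2^j$ range over the powers of two between $1/(2n^2)$ and the largest edge weight. The exponent $j$ takes $O(\log n)$ bits. Define an unweighted graph $G_\mu$ by deleting the edges of weight more than $2n^2\mu$, and replacing each other edge of weight $w$ by a path with $\lfloor w/\mu\rfloor+1$ edges. This graph has polynomial size and is computable in logarithmic space. A simple $s$--$t$ path of length $r$ in $G_\mu$ corresponds to a path of weight at most $\mu r$ in $G$.

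Suppose that $d=d_G(s,t)$ is finite. One of the values $\mu$ satisfies $\epsilon d/(2n)<\mu\le\epsilon d/n$. For this value, no edge of a shortest path is deleted, and
\[
\mu\cdot d_{G_\mu}(s,t)\le d+n\mu\le(1+\epsilon)d .
\]
Apply Lemma \ref{lem:path} to every $G_\mu$ in which $s$ and $t$ are connected, and choose the one for which $\mu$ times the length of the path is smallest. Recompute its path and output the original vertices on it. The weight of this path is at most $(1+\epsilon)^2d$. If $s$ and $t$ are disconnected in every $G_\mu$, report that no path exists. Replacing $\epsilon$ by $\epsilon/3$ proves the theorem.
\end{proof}

\subsection{Dependence on the Accuracy}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Given a directed graph $H$ on a set $V$ of $n$ vertices, form an undirected graph on $V\times\{0,\dots,k\}$. Join $(u,i)$ to $(v,i+1)$ whenever $u=v$ or $(u,v)$ is an arc of $H$. If $H$ has a path from $u$ to $v$ with at most $k$ arcs, then the distance from $(u,0)$ to $(v,k)$ is $k$. Otherwise, every path between them takes a step backward, and the distance is at least $k+2$. A $(1+1/k)$-approximation separates the two cases.

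Hence, the directed graph that records reachability within $k$ steps is computable from $H$ in space $O(S(n))$. Composing this transformation $\lceil\log n/\log k\rceil$ times gives the transitive closure of $H$, in space $O(S(n)\log n/\log k)$.
\end{proof}

\end{document}
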